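\documentclass[12pt]{article}

\usepackage{a4wide}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage[english]{babel}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\vol}{\textup{vol}}
\newcommand{\dist}{\textup{dist}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{remark}[theo]{Remark}
\newtheorem{ex}[theo]{Example}
\newtheorem{defi}[theo]{Definition}

\begin{document}
\title{Minimal triangulations of products}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\vspace{0.5cm}

The product of two simplicial complexes can be triangulated without new vertices. For spheres and tori, there are much smaller triangulations. We prove that for two closed surfaces this construction is optimal up to a logarithmic factor. In particular, the square of a surface of genus $g$ needs $g^{1-o(1)}$ vertices, whereas its homology only forces the order $g^{2/3}$. This follows from a bound on the volume of any closed manifold covered by a product of two negatively curved spaces, which is almost linear in the number of edges of any triangulation. For products of more than two negatively curved manifolds, we bound the volume by a power of the number of edges whose exponent does not depend on the number of factors.
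\end{abstract}

\section{Introduction}

Denote by $f_j(K)$ the number of $j$-dimensional simplices of a finite simplicial complex $K$, and by $\nu(M)$ the least number of vertices in a triangulation of a closed triangulable manifold $M$. For surfaces, $\nu$ is known. P.~J.~Heawood \cite{Hea} bounded it from below in terms of the Euler characteristic, and G.~Ringel and M.~Jungerman \cite{Rin, JunRin} proved that this bound is attained, with three exceptions. A surface of genus $g$ thus needs about $\sqrt{12 g}$ vertices. Much less is known in higher dimensions, see the survey \cite{Lutz}.

Products are among the first manifolds to consider. The product of two complexes carries staircase triangulations \cite{EilSteen}, whose $h$-vectors and Morse shellings were studied by J.-Y.~Welschinger in \cite{Wel}, the starting point of this paper. These triangulations are primitive, meaning that they use no new vertex, so that
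$$\nu(M_1 \times M_2) \leq \nu(M_1)\, \nu(M_2).$$
How much is lost by using them? Sometimes a lot. S.~Klee and I.~Novik \cite{KleeNov} triangulated $S^a \times S^b$ with $2a+2b+4$ vertices instead of $(a+2)(b+2)$, and W.~K\"uhnel and G.~Lassmann \cite{KuhLas} triangulated the $d$-torus with $2^{d+1}-1$ vertices instead of $3^d$. For the square of a surface of genus $g$, staircases use a number of vertices of order $g$. The best lower bound we are aware of has order $g^{2/3}$. It comes from K\"uhnel's inequality $\binom{f_0-4}{3} \geq 10(\chi -2)$ for four-manifolds \cite{Kuh}, or from the bounds by Betti numbers of \cite{NovSwa, KarWei}. We prove that the exponent given by staircases is the right one, see Corollary \ref{corsurfaces}.

\begin{theo}
\label{theointro1}
There exists $c>0$ such that for all closed connected surfaces $S_1$ and $S_2$, orientable or not, the number $N = \nu(S_1)\nu(S_2)$ satisfies
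$$\frac{c\, N}{(\log N)^2} \leq \nu(S_1 \times S_2) \leq N.$$
\end{theo}

The lower bound holds for every complex homotopy equivalent to $S_1 \times S_2$. It thus determines, with the same accuracy, the covering type of $S_1 \times S_2$ in the sense of M.~Karoubi and C.~Weibel \cite{KarWei}. See \cite{BorMin} for the covering type of a single surface and \cite{GMP} for estimates by cup products.

Theorem \ref{theointro1} follows from an inequality valid in all dimensions. It goes back to M.~Gromov and W.~Thurston \cite{Gro1} that, in negative curvature, the volume bounds the number of top-dimensional simplices from below. See \cite{BDDS, Buc} for products of surfaces and \cite{FHR} for locally symmetric spaces. Such a bound says little about vertices, since $n$ vertices may span far more than $n^2$ simplices. We prove that with two factors, the edges already account for the volume, see Theorem \ref{theotwo}.

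\begin{theo}
\label{theointro2}
Let $M_1$, $M_2$ be closed connected Riemannian manifolds of dimensions between $2$ and $d$, with sectional curvatures in $[-\kappa^2, -1]$. Then every triangulation $K$ of $M_1 \times M_2$ satisfies
$$\vol(M_1)\, \vol(M_2) \leq C f_1(K) \big(\log f_1(K)\big)^4,$$
where $C$ only depends on $d$ and $\kappa$.
\end{theo}

Finite covers show that this is optimal up to the logarithm. The manifold only needs to be locally a product, so that the inequality also holds for the quotients of $\HH^2 \times \HH^2$ by irreducible torsion-free cocompact lattices. It does not come from counting generators of the fundamental group. Their number is of order $g$ for the square of a surface of genus $g$, and it may even stay bounded in covers of growing volume \cite{Fuj}.

For the $k$-th power of a surface of genus $g$, the Betti numbers force only the order $g^{k/(k+1)}$, which is less than $g$ whatever $k$ is, while staircases give $g^{k/2}$. We prove that the true exponent grows linearly with $k$, see Theorem \ref{theomany} and Corollary \ref{cormany}.

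\begin{theo}
\label{theointro3}
For every $k \geq 2$ and $0<\alpha < 1/4$, there exists $c>0$ such that all closed connected surfaces $S_1, \dots , S_k$ of negative Euler characteristic satisfy
$$\nu(S_1 \times \dots \times S_k) \geq c \, \big( \nu(S_1) \cdots \nu(S_k) \big)^{\alpha}.$$
\end{theo}

We do not know the optimal exponent when $k \geq 3$, nor whether a logarithm is needed in Theorems \ref{theointro1} and \ref{theointro2}.

To prove Theorem \ref{theointro2}, we attach to every edge a region of small volume in each factor, where we call the edge light. Seen from any point of a factor, the non-light edges at a vertex end near only two directions. The heart of the paper is the fact that two graphs with this property cannot cover the edges of a simplex which is balanced in both factors, see Corollary \ref{cortwographs}. So at almost every point of the product, some edge is light in both factors.

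Several ingredients are borrowed. The light regions are built from Gromov's approximation by trees \cite{Gro2} and the heavy paths of D.~Sleator and R.~Tarjan \cite{SleTar}. They are related to the linear bound of I.~Benjamini and R.~Eldan \cite{BenEld} on the volume of a hyperbolic convex hull, which can be applied to the star of each vertex when there is a single factor. In a product, this would cost the square of the valence, hence a bound cubic in $f_0$, and we need instead a bound for each edge. The use of balanced visual directions comes from the barycenter method \cite{DouEar, BCG}, and the last step of Corollary \ref{cortwographs} is a classical remark on the complement of a graph, see \cite{HarRob}.

Section \ref{secprelim} fixes the notations and section \ref{secmain} states the results in full generality. Sections \ref{secaligned} and \ref{seclight} are independent of each other. The first one deals with graphs of unit vectors and the second one constructs the light regions. They are combined in section \ref{secproofs}.

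\tableofcontents

\section{Preliminaries}
\label{secprelim}

\subsection{Simplicial complexes}
\label{subsecsimpl}

The simplices of our complexes are determined by their vertices, so that $f_1(K) \leq f_0(K)^2$. The lower bounds only use the following property of a triangulation.

\begin{defi}
\label{defdominate}
A finite simplicial complex $K$ dominates a closed connected $m$-manifold $M$ iff there exist a field $\F$ and a continuous map $f : \vert K \vert \to M$ which induces a non-zero map $H_m(K ; \F) \to H_m(M ; \F)$.
\end{defi}

Every finite complex homotopy equivalent to $M$ dominates it, with $\F = \Z/2\Z$.

By \cite{Hea, Rin, JunRin}, if $S$ is a closed connected surface, $\nu(S)$ equals $\lceil \frac12 (7+\sqrt{49-24\chi(S)}) \rceil$ or this number plus one. We only use that
\begin{equation}
\label{eqsurface}
\nu(S) \leq 8 \text{ if } \chi(S) \geq 0 \quad \text{and} \quad \nu(S) \leq 10 \sqrt{\vert \chi(S) \vert} \text{ if } \chi(S)<0.
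\end{equation}

\subsection{Negative curvature}
\label{subseccurv}

We fix $d \geq 2$ and $\kappa \geq 1$ throughout the paper.

\begin{defi}
\label{defpinched}
A pinched space is a complete simply connected Riemannian manifold of dimension between $2$ and $d$ whose sectional curvatures lie in $[-\kappa^2, -1]$.
\end{defi}

Let $Y$ be a pinched space. We denote by $[a,b]$ the geodesic segment between two points and by $(a \vert b)_x = \frac12 \big( \dist(x,a) + \dist(x,b) - \dist(a,b) \big)$ their Gromov product at $x$. The latter is $1$-Lipschitz in $x$ and satisfies
$$0 \leq (a \vert b)_x \leq \dist(x, [a,b]) \quad \text{and} \quad (a \vert b)_x + (x \vert b)_a = \dist(a,x).$$
Moreover, expanding the definitions gives, for all $a,b,c \in Y$,
\begin{equation}
\label{eqposition}
(c \vert a)_o - (c \vert b)_o = \dist(a,o) - (b \vert c)_a \quad \text{for every } o \in [a,b].
\end{equation}

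We use the following standard facts, see \cite{BriHae, Gro2}. The space $Y$ is CAT$(-1)$ and the maps $\exp_x^{-1} : Y \to T_x Y$ are $1$-Lipschitz homeomorphisms. There is an absolute constant $c_0$ such that $(a \vert c)_x \geq \min \big( (a \vert b)_x , (b \vert c)_x \big) - c_0$ for all $a,b,c,x$. By repeated halving, every chain of points $a_0, \dots , a_j$ then satisfies
\begin{equation}
\label{eqchain}
(a_0 \vert a_j)_x \geq \min_{0 \leq i < j} (a_i \vert a_{i+1})_x - c_0 \lceil \log_2 j \rceil .
\end{equation}
Finally, by Bishop's comparison theorem, a ball of radius $r \leq r_0$ has volume at most $C r^2$, where $C$ only depends on $d$, $\kappa$ and $r_0$.

Once a point $x \in Y$ is chosen, we denote by $u_a \in T_x Y$ the unit vector pointing towards a point $a \neq x$.

\begin{lemma}
\label{lemmaangle}
Let $a,b \in Y \setminus \{ x \}$ and $r = \dist(x, [a,b])$. Then,
\begin{enumerate}
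\item $\vert u_a - u_b \vert \leq 4 e^{-r} \leq 4 e^{-(a \vert b)_x}$.
\item If $\vert u_a + u_b \vert \leq 1$, then $r \leq \vert u_a + u_b \vert$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\theta$ be the angle between $u_a$ and $u_b$, which we may assume positive. Passing to the comparison triangle in $\HH^2$ decreases neither $\theta$ nor $r$. Extending its two sides issued from $x$ to infinity preserves the angle and does not decrease the distance from $x$ to the third side. The formula for the angle of parallelism thus gives $\sin(\theta/2) \cosh r \leq 1$, or equivalently $\tanh r \leq \cos (\theta/2)$. Now $\vert u_a - u_b \vert = 2 \sin(\theta/2)$ and $\vert u_a + u_b \vert = 2 \cos(\theta/2)$, while $r \leq 2 \tanh r$ as long as $\tanh r \leq 1/2$.
\end{proof}

\subsection{Local products and balanced simplices}
\label{subseclocal}

\begin{defi}
\label{deflocal}
A local product with $k$ factors is a closed Riemannian manifold $M = \Gamma \backslash X$, where $X = X_1 \times \dots \times X_k$ is a product of pinched spaces and $\Gamma$ is a subgroup of $\textup{Isom}(X_1) \times \dots \times \textup{Isom}(X_k)$ which acts freely and properly discontinuously on $X$.
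\end{defi}

\begin{ex}
1) A product of closed connected manifolds whose universal covers are pinched spaces is a local product.

2) So is the quotient of $(\HH^2)^k$ by any torsion-free cocompact lattice of $\textup{PSL}_2(\R)^k$.
\end{ex}

Let $K$ dominate such a manifold through a map $f$. Pulling back the covering $X \to M$ provides a simplicial complex $\widetilde K$, on which $\Gamma$ acts freely with quotient $K$, together with a proper equivariant map $\tilde f = (\tilde f_1, \dots , \tilde f_k) : \vert \widetilde K \vert \to X$. We call a point $x = (x_1, \dots , x_k)$ of $X$ generic iff no $x_i$ lies on a segment $[\tilde f_i(v), \tilde f_i(v')]$, where $v, v'$ are possibly equal vertices of $\widetilde K$. Almost every point is generic. For such a point and a vertex $v$ of $\widetilde K$, we denote by $u^i_v \in T_{x_i} X_i$ the unit vector pointing towards $\tilde f_i(v)$.

\begin{lemma}
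\label{lemmabalanced}
Let $x$ be generic. For every vertex $v$ of $\widetilde K$ and every $i \in \{1, \dots , k\}$, let $w^i_v \in T_{x_i} X_i$ be a unit vector making an angle at most $\pi/4$ with $u^i_v$. Then there exist a simplex $\sigma$ of $\widetilde K$ and a probability measure $\lambda$ on its vertices such that $\sum_{v} \lambda_v w^i_v = 0$ for every $i \in \{1, \dots , k\}$.
\end{lemma}

\begin{proof}
Let $W : \vert \widetilde K \vert \to T_x X$ be affine on every simplex and send each vertex $v$ to $(w^1_v, \dots , w^k_v)$. We have to prove that $W$ has a zero. Let $D>0$ bound the diameters of the images of the simplices under $\tilde f$. Let $A$ be the subcomplex of those simplices $\sigma$ such that $\dist(x_i, \tilde f_i(\sigma)) > 2D$ for some $i$. Since $\tilde f$ is proper, $A$ contains all but finitely many simplices.

For such $\sigma$ and $i$, the vectors of $\exp_{x_i}^{-1} \tilde f_i (\sigma)$ have norms greater than $2D$ and mutual distances at most $D$. They all make an angle less than $\pi/6$ with a fixed one, say $\xi$. On $\sigma$, the $i$-th components of $\exp_x^{-1} \circ \tilde f$ and of $W$ thus both have a positive scalar product with $\xi$. So the linear homotopy between these two maps is a homotopy of maps of pairs $(\widetilde K, A) \to (T_x X, T_x X \setminus \{0\})$.

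Let $m = \dim M$, let $\bar x \in M$ be the image of $x$, and let $z$ be a simplicial $m$-cycle of $K$ over $\F$ such that $f_* [z] \neq 0$. The image of $f_*[z]$ in $H_m(M, M \setminus \{ \bar x \})$ is non-zero, by Theorem 3.26 of \cite{Hat}. The full preimage of $z$ in $\widetilde K$ is a finite cycle modulo $A$ and defines a class $\zeta \in H_m(\widetilde K, A)$. Over a small ball around $x$, the covering projections identify $\tilde f$ with $f$. By excision, $\tilde f_* \zeta$ is therefore non-zero in $H_m(X, X \setminus \{x\})$. Hence $W_* \zeta \neq 0$, which is impossible if $W$ does not vanish.
\end{proof}

\section{Main results}
\label{secmain}

\subsection{Two factors}
\label{subsectwo}

The following result contains Theorem \ref{theointro2}. It is proved in \S \ref{subsecprooftwo}.

\begin{theo}
\label{theotwo}
There exists $C = C(d, \kappa)$ such that for every local product $M$ with two factors and every finite simplicial complex $K$ which dominates $M$,
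$$\vol(M) \leq C f_1(K) \big( \log f_1(K) \big)^4 .$$
\end{theo}

\begin{remark}
Lifting a triangulation to a finite cover multiplies both $\vol(M)$ and $f_1(K)$ by the degree. The exponent of $f_1(K)$ in Theorem \ref{theotwo} is thus optimal.
\end{remark}

We deduce Theorem \ref{theointro1} in the following form.

\begin{cor}
\label{corsurfaces}
There exists $c>0$ with the following property. Let $S_1$, $S_2$ be closed connected surfaces and $N = \nu(S_1)\nu(S_2)$. Then $S_1 \times S_2$ has a triangulation with $N$ vertices, and every finite simplicial complex homotopy equivalent to $S_1 \times S_2$ has at least $cN/(\log N)^2$ vertices.
\end{cor}

\begin{proof}
A staircase triangulation of the product of two minimal triangulations has $N$ vertices, see \S II.8 of \cite{EilSteen}. Let $K$ be homotopy equivalent to $S_1 \times S_2$, with $n$ vertices. We may assume that $n \leq N$. If both Euler characteristics are negative, we equip the surfaces with hyperbolic metrics. From (\ref{eqsurface}), the Gauss--Bonnet formula and Theorem \ref{theotwo}, we get
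$$4 \pi^2 \, 10^{-4} N^2 \leq 4 \pi^2 \chi(S_1) \chi(S_2) = \vol (S_1 \times S_2) \leq 16 \, C n^2 (\log N)^4 .$$
If both are non-negative, then $N \leq 64$ and there is nothing to prove. Otherwise, we may assume that $\chi(S_1) < 0 \leq \chi(S_2)$. Then $n^2 \geq f_1(K) \geq \dim H_1(K ; \Z/2\Z) \geq \vert \chi(S_1) \vert$, so that $N \leq 80 n$ by (\ref{eqsurface}).
\end{proof}

The upper bound theorem of I.~Novik \cite{Nov} gives a quadratic bound on the number of faces of a triangulated four-manifold whose second Betti number is at most twice the first one. This hypothesis fails for products of surfaces of large genera, but the bound survives up to a logarithm.

\begin{cor}
\label{corupper}
There exists $C>0$ such that every triangulation with $n$ vertices of a closed four-manifold locally isometric to $\HH^2 \times \HH^2$ has at most $C n^2 (\log n)^4$ faces.
\end{cor}

\begin{proof}
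We may assume that the manifold $M$ is connected and, passing to a double cover if necessary, that it is a local product. The Dehn--Sommerville relations give $f_4 = 2 f_1 - 6 f_0 + 6 \chi(M)$, and $\chi(M) = \vol(M)/4\pi^2$ by the Gauss--Bonnet formula. Theorem \ref{theotwo} then bounds $f_4$, and the number of faces is at most $32 f_4$.
\end{proof}

\subsection{Any number of factors}
\label{subsecmany}

The next result is proved in \S \ref{subsecproofmany}.

\begin{theo}
\label{theomany}
Let $M$ be a local product with $k \geq 2$ factors and let $K$ be a finite simplicial complex which dominates $M$.
\begin{enumerate}
\item If $M = M_1 \times \dots \times M_k$, where each $M_i$ is a closed quotient of $X_i$, then for every $0 < \rho < \frac{1}{2d}$, $f_1(K) \geq c \, \vol(M)^{\rho}$, where $c = c(d, \kappa, k, \rho) > 0$.
\item In any case, $\vol(M) \leq C f_0(K)^{6 d \log k + 3}$, where $C = C(d, \kappa, k)$.
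\end{enumerate}
\end{theo}

For quotients of $(\HH^2)^k$, bounding the middle Betti number by the number of $k$-simplices would give the exponent $k+1$ in the second part. The first part implies Theorem \ref{theointro3}.

\begin{cor}
\label{cormany}
Let $S_1, \dots , S_k$, $k \geq 2$, be closed connected surfaces of negative Euler characteristic and let $0<\alpha<1/4$. Then every finite simplicial complex homotopy equivalent to their product has at least $c \, (\nu(S_1) \cdots \nu(S_k))^\alpha$ vertices, where $c = c(k, \alpha)>0$.
\end{cor}

\begin{proof}
For hyperbolic metrics, $\vol(S_i) \geq 2\pi \, \nu(S_i)^2/100$ by (\ref{eqsurface}). We apply the first part of Theorem \ref{theomany} with $d=2$ and $\rho = \alpha$, and use $f_1 \leq f_0^2$.
\end{proof}

\section{Aligned graphs}
\label{secaligned}

In this section, $E$ is a Euclidean vector space, $0 < \eps \leq 10^{-3}$ and $\eta = 3 \eps$.

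\begin{defi}
\label{defaligned}
Let $G$ be a finite graph, every vertex $v$ of which carries two unit vectors $u_v, h_v \in E$ such that $\delta_v = \vert u_v + h_v \vert > 0$. It is said to be $\eps$-aligned iff for every vertex $v$ and every neighbor $b$ of $v$,
$$\min \big( \vert u_b - u_v \vert , \vert u_b - h_v \vert \big) \leq \eps \delta_v .$$
\end{defi}

Note that the tolerance $\eps \delta_v$ is at most $2 \eps$ and shrinks as $u_v$ and $h_v$ become antipodal.

\subsection{Long edges}
\label{subseclong}

Let $G$ be $\eps$-aligned. The length of an edge $pq$ is $\vert u_p - u_q \vert$, and the edge is called long iff its length exceeds $2 \eps$.

\begin{lemma}
\label{lemmalong}
Let $pq$ be a long edge and $\delta = \vert u_p + u_q \vert$. Then $\vert u_p - h_q \vert \leq \eps \delta_q$ and $\delta > 0$. Moreover, if a vertex $r$ is equal or adjacent to $p$ or to $q$, then $u_r$ lies within $\eta \delta$ of $u_p$ or of $u_q$.
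\end{lemma}

\begin{proof}
Since $\vert u_p - u_q \vert > \eps \delta_q$, Definition \ref{defaligned} gives $\vert u_p - h_q \vert \leq \eps \delta_q$. Thus $\delta \geq (1-\eps) \delta_q > 0$. If $r$ is adjacent to $q$, then $u_r$ lies within $\eps \delta_q$ of $u_q$ or within $2 \eps \delta_q$ of $u_p$, and $2 \eps \delta_q \leq \eta \delta$. The roles of $p$ and $q$ are symmetric.
\end{proof}

A vertex of $G$ is called central iff it is joined to every other vertex by a path with at most two edges.

\begin{lemma}
\label{lemmacentral}
Let $pq$ be an edge of length at least $1/4$ and $\delta = \vert u_p + u_q \vert$. Then for every central vertex $z$, the vector $u_z$ lies within $3 \eta \delta$ of $u_p$ or of $u_q$.
\end{lemma}

\begin{proof}
Choose a vertex $r$ equal or adjacent to both $z$ and $p$, and a vertex $s$ equal or adjacent to both $z$ and $q$. By Lemma \ref{lemmalong}, each of $u_r$, $u_s$ lies within $\eta \delta$ of $u_p$ or of $u_q$.

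Assume first that $\vert u_r - u_q \vert \leq \eta \delta$. Then $\vert u_r - u_p \vert \geq 1/4 - 2 \eta$, so that $rp$ is a long edge, and $\vert u_r + u_p \vert \leq (1+\eta) \delta$. By Lemma \ref{lemmalong} applied to this edge, $u_z$ lies within $\eta (1+\eta) \delta$ of $u_r$ or of $u_p$, and the result follows. The case $\vert u_s - u_p \vert \leq \eta \delta$ is symmetric.

We may thus assume that $\vert u_r - u_p \vert \leq \eta \delta$ and $\vert u_s - u_q \vert \leq \eta \delta$. Then $\vert u_r - u_s \vert > 1/5$, and by symmetry we may assume that $\vert u_z - u_s \vert > 1/10$. So $zs$ is a long edge, and we set $\delta' = \vert u_z + u_s \vert$. By Lemma \ref{lemmalong}, $u_r$ lies within $\eta \delta' \leq 2 \eta$ of $u_z$ or of $u_s$, necessarily of $u_z$. Hence $\vert u_z - u_p \vert \leq \eta \delta' + \eta \delta$. It follows that
$$\delta' \leq \delta + \vert u_z - u_p \vert + \vert u_s - u_q \vert \leq \delta + \eta \delta' + 2 \eta \delta ,$$
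so that $\delta' \leq 2 \delta$ and $\vert u_z - u_p \vert \leq 3 \eta \delta$.
\end{proof}

\subsection{Pairs of balanced graphs}
\label{subsecpairs}

\begin{theo}
\label{theocentral}
Let $G$ be $\eps$-aligned and let $\lambda$ be a probability measure on its vertices such that $\sum_v \lambda_v u_v = 0$. Then the set $Z$ of central vertices satisfies $\lambda(Z) < 1/2$.
\end{theo}

\begin{proof}
We first prove that
\begin{equation}
\label{eqdiam}
\vert u_z - u_{z'} \vert < 1 \quad \text{for all } z, z' \in Z.
\end{equation}
Assume that $z, z' \in Z$ violate (\ref{eqdiam}) and set $\mu = u_z + u_{z'}$. Let $y$ be any vertex. Its vector $u_y$ is at distance at least $1/2$ from $u_z$ or from $u_{z'}$. A path with at most two edges from $y$ to the corresponding central vertex contains an edge $pq$ of length at least $1/4$, and $y$ is equal or adjacent to $p$ or to $q$. Set $\delta = \vert u_p + u_q \vert$. By Lemma \ref{lemmacentral}, each of $u_z$, $u_{z'}$ lies within $3 \eta \delta$ of $u_p$ or of $u_q$. They are not near the same one, since $6 \eta \delta < 1$. Therefore $\vert \mu \vert \geq (1 - 6 \eta) \delta > 0$, and by Lemma \ref{lemmalong}, $u_y$ lies within $4 \eta \delta \leq 5 \eta \vert \mu \vert$ of $u_z$ or of $u_{z'}$. Since $\langle u_z , \mu \rangle = \langle u_{z'} , \mu \rangle = \vert \mu \vert^2/2$, we get
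$$\langle u_y , \mu \rangle \geq (1/2 - 5 \eta) \vert \mu \vert^2 > 0 .$$
This holds for every vertex $y$ and contradicts $\sum_v \lambda_v u_v = 0$. So (\ref{eqdiam}) is proved.

Assume now that $\lambda(Z) \geq 1/2$ and fix $z \in Z$. Let $y$ be a vertex which minimizes $\langle u_z , u_y \rangle$ and denote this minimum by $- \beta$. Since $\sum_v \lambda_v u_v = 0$, we have $\beta \geq 0$, that is $\vert u_z - u_y \vert \geq \sqrt 2$. A path with at most two edges from $z$ to $y$ contains an edge $pq$ of length at least $1/4$. Set again $\delta = \vert u_p + u_q \vert > 0$. By Lemma \ref{lemmalong}, after exchanging $p$ and $q$ if necessary, $\vert u_z - u_p \vert \leq \eta \delta$ and $\vert u_y - u_q \vert \leq \eta \delta$. In particular, $\vert u_z + u_y \vert \geq (1 - 2 \eta) \delta$.

Let $z' \in Z$. If $u_{z'}$ were within $3 \eta \delta$ of $u_q$, we would have $\vert u_z - u_{z'} \vert \geq \sqrt 2 - 8 \eta > 1$, against (\ref{eqdiam}). By Lemma \ref{lemmacentral}, it is thus within $3 \eta \delta$ of $u_p$, so that $\vert u_z - u_{z'} \vert \leq 4 \eta \delta < \vert u_z + u_y \vert$. This gives
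$$\langle u_z , u_{z'} \rangle = 1 - \tfrac12 \vert u_z - u_{z'} \vert^2 > 1 - \tfrac12 \vert u_z + u_y \vert^2 = \beta .$$
We conclude that $0 = \sum_v \lambda_v \langle u_z , u_v \rangle > \beta \lambda(Z) - \beta (1 - \lambda(Z)) \geq 0$, a contradiction.
\end{proof}

\begin{cor}
\label{cortwographs}
Let $G_1$, $G_2$ be $\eps$-aligned graphs on the same set of vertices, with vectors $(u^1_v, h^1_v)$ and $(u^2_v, h^2_v)$ in two Euclidean spaces. Assume that one probability measure $\lambda$ satisfies both $\sum_v \lambda_v u^1_v = 0$ and $\sum_v \lambda_v u^2_v = 0$. Then there are two distinct vertices which are adjacent neither in $G_1$ nor in $G_2$.
\end{cor}

\begin{proof}
By Theorem \ref{theocentral}, some vertex $z$ is central in neither graph. Let $y \neq z$ be a vertex which is not joined to $z$ in $G_1$ by a path with at most two edges. If $G_1 \cup G_2$ were complete, $zy$ would be an edge of $G_2$. Any third vertex is not adjacent to both $z$ and $y$ in $G_1$, so it would be adjacent to one of them in $G_2$. Then $z$ would be central in $G_2$.
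\end{proof}

\subsection{Density of the missing edges}
\label{subsecdensity}

With more than two factors, we need a positive proportion of missing edges, and for this we balance other vectors. For every vertex $v$ of an aligned graph, set
\begin{equation}
\label{eqw}
m_v = \frac{u_v + h_v}{\delta_v} \quad \text{and} \quad w_v = \frac{u_v + m_v}{\vert u_v + m_v \vert}.
\end{equation}
Since $\langle u_v , m_v \rangle = \delta_v/2 > 0$, the unit vector $w_v$ makes an angle less than $\pi/4$ with both $u_v$ and $m_v$.

\begin{prop}
\label{propdensity}
Let $G$ be $\eps$-aligned and let $\lambda$ be a probability measure on its vertices such that $\sum_v \lambda_v w_v = 0$. Then two independent random vertices of law $\lambda$ are distinct and non-adjacent with probability at least $\frac{1}{2 \dim E} - 3 \eps$.
\end{prop}

\begin{proof}
Let $pq$ be an edge. If it is not long, the angle between $u_p$ and $u_q$ is at most $2 \arcsin \eps \leq 4 \eps$. If it is long, then $\vert u_p + u_q - \delta_q m_q \vert \leq \eps \delta_q$ by Lemma \ref{lemmalong}, so that $m_q$ makes an angle at most $\arcsin \eps$ with $u_p + u_q$. The same holds for $m_p$, and the angle between $m_p$ and $m_q$ is at most $4 \eps$. In both cases, the angle between $w_p$ and $w_q$ is at most $\pi/2 + 4 \eps$, so that $\langle w_p , w_q \rangle \geq -4 \eps$.

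Let now $p, q$ be independent of law $\lambda$ and $t = \langle w_p , w_q \rangle$. The mean of $t$ vanishes. The mean of $t^2$ is the squared Hilbert--Schmidt norm of $\sum_v \lambda_v w_v \otimes w_v$. This operator has trace one, so that this mean is at least $1/\dim E$. The mean of $t(t-1)/2$ is thus at least $\frac{1}{2 \dim E}$. But this quantity never exceeds one, and it is at most $3 \eps$ when $p$ and $q$ are equal or adjacent.
\end{proof}

\section{Light regions in a pinched space}
\label{seclight}

In this section, $Y$ is a pinched space, $0 < \eps \leq 10^{-3}$, and $C$ denotes constants which only depend on $d$, $\kappa$ and $\eps$. The unit vectors $u_a$ are based at the variable point $x$, see \S \ref{subseccurv}. Our aim is the following result.

\begin{theo}
\label{theolight}
Let $v \in Y$ and let $B$ be a family of at most $n$ points of $Y$, not necessarily distinct, where $n \geq 2$. Then there exist Borel sets $P_b \subset Y$, $b \in B$, each of volume at most $C (\log n)^2$, with the following property. For every $x \neq v$ lying on none of the segments $[v,b]$, $b \in B$, there exists a unit vector $h \in T_x Y$ such that $u_v + h \neq 0$ and
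$$\min \big( \vert u_b - u_v \vert , \vert u_b - h \vert \big) \leq \eps \vert u_v + h \vert \quad \text{for every } b \in B \text{ with } x \notin P_b.$$
\end{theo}

\subsection{Thickened triangles}
\label{subsectriangles}

For $b, \ell \in Y$, let $Q(b, \ell)$ be the set of points $x \notin \{ v, b, \ell \}$ such that
$$\min \big( \vert u_b - u_v \vert , \vert u_b - u_\ell \vert \big) > \eps \vert u_v + u_\ell \vert .$$

\begin{lemma}
\label{lemmavolume}
Let $b, \ell \in Y$, $0 < \tau \leq 1$ and $R \geq 1$. Then,
\begin{enumerate}
\item $\vol \{ x \in Q(b,\ell) \, : \, \vert u_v + u_\ell \vert \leq \tau \} \leq C \tau (1 + \log (1/\tau))$.
\item $\vol \{ x \in Q(b,\ell) \, : \, (v \vert \ell)_x \leq R \} \leq C R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x$ belong to the first set and let $o$ be its nearest point on $[v, \ell]$. By Lemma \ref{lemmaangle}, $\dist(x,o) \leq \vert u_v + u_\ell \vert \leq \tau$. Set $s = \dist(v,o) - (b \vert \ell)_v$. By (\ref{eqposition}), one of the non-negative numbers $(b \vert v)_o$, $(b \vert \ell)_o$ is at least $\vert s \vert$. So one of $(b \vert v)_x$, $(b \vert \ell)_x$ is at least $\vert s \vert - 1$. Lemma \ref{lemmaangle} and the definition of $Q(b,\ell)$ then give
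$$\dist(x,o) \leq \vert u_v + u_\ell \vert < 4 \eps^{-1} e^{1 - \vert s \vert}.$$
For an integer $j \geq 0$, the points $x$ such that $j \leq \vert s \vert < j+1$ thus lie within $r_j = \min (\tau , 4 \eps^{-1} e^{1-j})$ of the union of two segments of length at most one. They are covered by at most $4/r_j$ balls of radius $2 r_j$, of total volume at most $C r_j$. Summing over $j$ proves the first part.

For the second part, the first one with $\tau = 1$ takes care of the points where $\vert u_v + u_\ell \vert \leq 1$. At any other point $x$ of the set, $\vert u_b - u_v \vert$ and $\vert u_b - u_\ell \vert$ both exceed $\eps$. By Lemma \ref{lemmaangle}, $\dist(x, [v,b])$ and $(b \vert \ell)_x$ are then at most $C_1 = \log (4/\eps)$. At the nearest point $o$ to $x$ on $[v,b]$, both $(\ell \vert v)_o$ and $(\ell \vert b)_o$ thus lie in $[0, R + 2 C_1]$. By (\ref{eqposition}), $\vert \dist(v,o) - (b \vert \ell)_v \vert \leq R + 2 C_1$. So $x$ lies within $C_1$ of a fixed segment of length at most $2R + 4 C_1$, and this neighborhood has volume at most $CR$.
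\end{proof}

\subsection{Clusters and leaders}
\label{subsecleaders}

For $t \in \R$, join two members $b, b'$ of $B$ whenever $(b \vert b')_v \geq t$, and call the connected components of this graph the $t$-clusters. A cluster is a $t$-cluster for some $t$. Any two clusters are nested or disjoint, and singletons are clusters. A cluster with at least two members is thus partitioned by its maximal proper subclusters, which we call its children.

We assign a leader to every cluster by induction. The leader of a singleton is its member. The leader of any other cluster is the leader of one of its children of greatest cardinality, chosen once and for all. For $b \in B$, let $\Lambda(b)$ be the set of leaders of the clusters which contain $b$.

\begin{lemma}
\label{lemmaleaders}
For every $b \in B$, $\# \Lambda(b) \leq 1 + \log_2 n$.
\end{lemma}

\begin{proof}
The clusters containing $b$ form a chain, each being a child of the next one. If the leader changes at some step, the larger cluster has another child at least as large as the smaller one, so that the cardinality at least doubles.
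\end{proof}

\subsection{Proof of Theorem \ref{theolight}}

Set $R = \log (4n/\eps) + c_0 (2 + \log_2 n)$ and, for every $b \in B$,
$$P_b = \bigcup_{\ell \in \Lambda(b)} \{ x \in Q(b,\ell) \, : \, (v \vert \ell)_x \leq R \} \; \cup \; \bigcup_{\ell \in B} \{ x \in Q(b,\ell) \, : \, \vert u_v + u_\ell \vert \leq 1/n \}.$$
By Lemmas \ref{lemmavolume} and \ref{lemmaleaders}, the first union has volume at most $C (\log n)^2$ and the second one at most $C \log n$.

Let $x$ be as in the statement and let $F$ be the set of those $b \in B$ such that $\vert u_b - u_v \vert > \eps/n$. If $F$ is empty, the vector $h = u_v$ has the required property. Assume that it is not. For every $b \in F$, Lemma \ref{lemmaangle} gives $(v \vert b)_x \leq \log (4n/\eps)$, that is
$$(x \vert b)_v \geq \dist(v,x) - \log (4n/\eps).$$
Set $t = \dist(v,x) - \log (4n/\eps) - c_0$. By (\ref{eqchain}), $F$ is contained in a single $t$-cluster. Let $\ell$ be its leader. There is a chain from $x$ to $\ell$, with at most $n$ steps, in which the Gromov products at $v$ of consecutive points are at least $t$. By (\ref{eqchain}) again, $(x \vert \ell)_v \geq t - c_0 \lceil \log_2 n \rceil$, so that $(v \vert \ell)_x \leq R$.

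We set $h = u_\ell$, which differs from $-u_v$ since $x \notin [v, \ell]$. Let $b \in B$ violate the required inequality, which means that $x \in Q(b, \ell)$. If $b \in F$, then $\ell \in \Lambda(b)$ and $x$ belongs to the first union defining $P_b$. If $b \notin F$, then $\eps \vert u_v + u_\ell \vert < \vert u_b - u_v \vert \leq \eps/n$ and $x$ belongs to the second one. $\square$

\section{Counting the edges of a triangulation}
\label{secproofs}

\subsection{Light edges}
\label{subseclightedges}

Let $K$ dominate a local product $M$ with $k \geq 2$ factors, let $0 < \eps \leq 10^{-3}$, and let us keep the notations of \S \ref{subseclocal}. We write $f_j$ for $f_j(K)$. Since $K$ has dimension at least four, $f_1 \geq 10$, and every vertex of $\widetilde K$ has at most $f_1$ neighbors.

Choose one vertex $v$ in each $\Gamma$-orbit of $\widetilde K$. For every $i \in \{1, \dots , k\}$, apply Theorem \ref{theolight} in $X_i$, with $n = f_1$, to the point $\tilde f_i(v)$ and the family of points $\tilde f_i(b)$, where $b$ runs over the neighbors of $v$. We get sets $P^i_{v,b} \subset X_i$. As $\Gamma$ acts freely on the vertices, we may extend this definition to all of them by equivariance. For an edge $e = vb$ of $\widetilde K$, set $P^i_e = P^i_{v,b} \cup P^i_{b,v}$. Then $P^i_{\gamma e} = \gamma_i P^i_e$ for every $\gamma = (\gamma_1, \dots , \gamma_k) \in \Gamma$, and
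\begin{equation}
\label{eqL}
\vol (P^i_e) \leq L, \quad \text{where } L = C(d, \kappa, \eps) (\log f_1)^2 .
\end{equation}

Let $x \in X$ be generic. We call an edge $e$ of $\widetilde K$ $i$-light at $x$ iff $x_i \in P^i_e$. For a simplex $\sigma$ of $\widetilde K$, let $G_i(\sigma)$ be the graph formed by the vertices of $\sigma$ and those of its edges which are not $i$-light at $x$. Theorem \ref{theolight} provides a unit vector $h^i_v \in T_{x_i} X_i$ for every vertex $v$ of $\widetilde K$. By construction, the vectors $(u^i_v, h^i_v)$ make all the graphs $G_i(\sigma)$ $\eps$-aligned.

\subsection{Proof of Theorem \ref{theotwo}}
\label{subsecprooftwo}

We take $k=2$ and $\eps = 10^{-3}$. Let $x$ be generic. Lemma \ref{lemmabalanced}, applied with $w^i_v = u^i_v$, provides a simplex $\sigma$ and a probability measure $\lambda$ on its vertices such that $\sum_v \lambda_v u^1_v = 0$ and $\sum_v \lambda_v u^2_v = 0$. By Corollary \ref{cortwographs}, some edge $e$ of $\sigma$ belongs neither to $G_1(\sigma)$ nor to $G_2(\sigma)$. This means that $x \in P^1_e \times P^2_e$.

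The sets $P^1_e \times P^2_e$ thus cover almost all of $X$, and the image of such a set in $M$ only depends on the image of $e$ in $K$. We deduce that $\vol(M) \leq f_1 L^2$, and the result follows from (\ref{eqL}). $\square$

\subsection{Proof of Theorem \ref{theomany}}
\label{subsecproofmany}

Let $0 < \rho' < \frac{1}{2d}$ and choose $\eps$ such that $\frac{1}{2d} - 3 \eps \geq \rho'$. Let $x$ be generic. We define $w^i_v$ from $(u^i_v, h^i_v)$ by (\ref{eqw}) and apply Lemma \ref{lemmabalanced} to these vectors, which provides a simplex $\sigma$ and a measure $\lambda$. By Proposition \ref{propdensity}, the following holds.
\begin{quote}
$(*)$ For every $i \in \{1, \dots , k\}$, two independent vertices of law $\lambda$ span an edge which is $i$-light at $x$ with probability at least $\rho'$.
\end{quote}

For the first part, we fix $\rho'$ between $\rho$ and $\frac{1}{2d}$, set $a_i = \max (1, \vol(M_i)/L)$ and $a = a_1 \cdots a_k$, and claim that $a^{\rho'} \leq 2^k f_1$. We may assume that $a>1$. By $(*)$, the sum of the $\log a_i$ over the indices $i$ for which the random pair is an $i$-light edge has mean at least $\rho' \log a$. So there are an edge $e$ and a set $I \subset \{1, \dots , k\}$ with $\prod_{i \in I} a_i \geq a^{\rho'}$ such that $x$ belongs to
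$$\prod_{i \in I} P^i_e \times \prod_{i \notin I} X_i .$$
The image of $P^i_e$ in $M_i$ has volume at most $\min (L, \vol(M_i)) = \vol(M_i)/a_i$. The image of the above product in $M$ thus has volume at most $a^{-\rho'} \vol(M)$. There are at most $2^k f_1$ such images and they cover almost all of $M$, which proves the claim. Hence
$$\vol(M) \leq L^k a \leq L^k (2^k f_1)^{1/\rho'}.$$
Since $1/\rho' < 1/\rho$, (\ref{eqL}) shows that the right-hand side is at most $C(d, \kappa, k, \rho) f_1^{1/\rho}$.

For the second part, we take $\rho' = \frac{1}{3d}$ and $s = \lfloor 3 d \log k \rfloor + 1$, so that $k (1 - \rho')^s < 1$. By $(*)$, with positive probability $s$ independent random pairs include an $i$-light edge for every $i$. So $\sigma$ has a face $\tau$ with at most $2s$ vertices such that $x$ belongs to $\prod_{i=1}^k \big( \bigcup_{e \subset \tau} P^i_e \big)$. This set has volume at most $(2 s^2 L)^k$, and $K$ has at most $f_0^{2s}$ non-empty faces with at most $2s$ vertices. We deduce that
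$$\vol(M) \leq (2 s^2 L)^k f_0^{2s} \leq C(d, \kappa, k) f_0^{2s+1},$$
and $2s+1 \leq 6 d \log k + 3$. $\square$

\end{document}
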